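# The cohomology of supersingular special cycles

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper we determine the $\ell$-adic cohomology of the special cycles which occur in the arithmetic Siegel–Weil formula for a quadratic space of signature $(n,2)$, at an odd prime of good reduction. Although these cycles are in general singular and reducible, their cohomology turns out to be pure and concentrated in even degrees. Each of their Betti numbers is a Fourier coefficient of a Siegel Eisenstein series. The cell decomposition on which this rests, and the purity, also hold for unitary groups of signature $(n-1,1)$.

The starting point is the paper [6] of Kudla and Rapoport on the case $n=2$. On an integral model of a Hilbert–Blumenthal surface, three independent special endomorphisms can cut out a curve in the fiber at an inert prime. In [6] each connected component of such a curve is shown to be a tree of projective lines, and the number of lines is expressed as a representation density. The authors ask whether the numbers of components have a modular generating function, and whether they are related to Eisenstein series ([6], after (I.8) and after Proposition 8.17). They raise the same question for $n=3$.

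The other problem left open in [6], that of computing the intersection multiplicities, was solved by Terstiege [15] and, for all $n$, by Li and Zhang [9]. Here we return to the question about components. For large $n$, a special cycle is a union of Deligne–Lusztig varieties of high dimension, glued along a region in a building of high rank, and the number of components is only its top Betti number. We answer the question for all $n$ and all Betti numbers.

To state the results, let $p$ be odd and let $\mathcal N$ be the reduced scheme underlying a connected component of the Rapoport–Zink space which uniformizes the supersingular locus. We refer to the orthogonal and unitary cases as (O) and (U). Let $V$ be the space of special quasi-endomorphisms, resp. quasi-homomorphisms. A finitely generated submodule $L\subset V$ defines a special cycle $\mathcal Z(L)\subset\mathcal N$, to which we give the reduced structure. For $k\ge0$, define an étale cover $H_k$ of the affine space with coordinates $x_1,\dots,x_k$ by

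$$
\begin{aligned}
&a_{ij}^p-a_{ij}=x_ix_j^p-x_i^px_j, && 1\le i<j\le k, &&\text{in case (O)},\\
&a_{ij}+a_{ji}^p+x_ix_j^p=0, && 1\le i,j\le k, &&\text{in case (U)}.
\end{aligned}\tag{I.1}
$$

**Theorem 1.** *Every nonempty special cycle $\mathcal Z(L)$, including $\mathcal Z(0)=\mathcal N$, has an exhaustive filtration by proper closed subvarieties whose successive differences are finite disjoint unions of varieties $H_k$. Exactly one of these cells is a point. In particular, $\mathcal Z(L)$ is connected.*

**Theorem 2.** *If $\mathcal Z(L)$ is proper, then $H^a(\mathcal Z(L))$ is pure of weight $a$, and the restriction to any special cycle $\mathcal Z(L')$ with $L'\supset L$ is surjective. In case (O), the cohomology vanishes in odd degrees and the homology is spanned by algebraic cycles.*

In case (O), the cycle is proper when $L$ is nondegenerate of rank $n+1$. Let $T$ be the matrix of the quadratic form on such an $L$, and let $S_k$ be the matrix of a vertex lattice of index $k$ (see §0). Write $b_a$ for the Betti numbers and $\alpha_p$ for representation densities.

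**Theorem 3.** *In this situation,*

$$
\sum_a b_a(\mathcal Z(L))\,t^a=\sum_k 2p^{2k+2}\,\frac{\alpha_p(S_k,T)}{\alpha_p(S_k,S_k)}\ \prod_{i=1}^k(t^2-p^{2i}).\tag{I.2}
$$

For $n=2$, the coefficient of $t^2$ is formula (I.7) of [6]. The unitary analogue is contained in Theorem 4.2 and Proposition 4.3.

Now let $\mathcal Z(T,\omega)$, for $T\in\mathrm{Sym}_{n+1}(\mathbb Q)$, be the global special cycles on the smooth model over $\mathbb Z_{(p)}$ of a Shimura variety of signature $(n,2)$.

**Theorem 4.** *For each $a$ there is an explicit holomorphic Siegel Eisenstein series of genus $n+1$ and weight $\frac n2+1$ whose $T$-th Fourier coefficient, for every $T>0$, is $b_a(\mathcal Z(T,\omega)\otimes\bar{\mathbb F}_p)$. The same holds for the number of irreducible components.*

Theorem 5.1 also interprets the singular coefficients and treats lower genus.

Several parts of this picture were known. The stratification of $\mathcal N$ by Deligne–Lusztig varieties is due to Vollaard and Wedhorn [18] and to Howard and Pappas [4]. The dimension of the special cycles was studied in [7] and [13], and Vandenbergen [16] proved connectedness in the unitary case. The cohomology of a single open stratum was computed by Lusztig [10]; for its closure, see [8], [9] and [11]. The method of proving purity by a paving is familiar from affine Springer fibers [3], and decompositions by position relative to a fixed lattice appear in [17] and [2].

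The new points are that one such decomposition is compatible with all special cycles through a given superspecial point, and that its cells are the varieties (I.1). Uniformization alone gives modularity for numbers of components and for alternating sums of Betti numbers. It is purity which separates the degrees. Our results concern only the reduced cycles. They give no new intersection multiplicities, and we do not treat $p=2$ or bad reduction.

Section 0 contains the combinatorics of lattices, and section 1 recalls what we need about $\mathcal N$. In section 2 we study a single cell. Theorems 1 and 2 are proved in section 3, Theorem 3 in section 4, and Theorem 4 in section 5. Section 6 gives examples.

**Table of contents**

0. Preliminaries on lattices
1. Rapoport–Zink spaces and special cycles
2. The open cell of a Deligne–Lusztig variety
3. Cell decomposition and purity
4. Betti numbers and representation densities
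5. Generating series
6. Examples

**Notation.** We write $\mathbb F=\bar{\mathbb F}_p$. Cohomology has coefficients in $\bar{\mathbb Q}_\ell$, with $\ell\neq p$, and $H_a$ is the dual of $H^a_c$. For a variety $Y$ over $\mathbb F$, put

$$
P(Y;t)=\sum_{a,w}(-1)^{a+w}\dim\mathrm{gr}^W_wH_c^a(Y)\ t^w .
$$

This polynomial is additive for constructible partitions and invariant under bijective morphisms. If each $H^a_c(Y)$ is pure of weight $a$, it equals $\sum_a\dim H_c^a(Y)\,t^a$. A subspace is called isotropic if the form vanishes identically on it.

## §0. Preliminaries on lattices

We treat two cases together.

- **(O)** $V$ is a quadratic space over $\mathbb Q_p$ of dimension $n+2\ge3$, with determinant of even valuation.
- **(U)** $V$ is a hermitian space over $\mathbb Q_{p^2}$ of dimension $n$.

In both cases we assume that $V$ contains no self-dual lattice. We write $(\ ,\ )$ for the form and $\Lambda^\vee$ for the dual of a lattice $\Lambda$. Modules are taken over $\mathbb Z_p$, resp. $\mathbb Z_{p^2}$.

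A *vertex lattice* is a lattice with $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. It determines two nondegenerate spaces over the residue field,

$$
\Omega_\Lambda=\Lambda^\vee/\Lambda,\qquad \bar\Lambda=\Lambda/p\Lambda^\vee,
$$

with forms induced by $p(\ ,\ )$ and $(\ ,\ )$ respectively. Their Witt classes are the two residue forms of $V$, and so do not depend on $\Lambda$.

The vertex lattices $\Lambda'\supset\Lambda$ correspond to the isotropic subspaces $I=\Lambda'/\Lambda$ of $\Omega_\Lambda$, and $\Omega_{\Lambda'}=I^\perp/I$. In particular, $\Omega_\Lambda$ is not hyperbolic. We call its Witt index $k=k(\Lambda)$ the *index* of $\Lambda$. Thus $\dim\Omega_\Lambda$ is $2k+2$ in case (O) and $2k+1$ in case (U). Every vertex lattice lies in one of index $0$. By the Jordan decomposition, two vertex lattices of the same index are isometric.

Fix a vertex lattice $\Lambda_0$ of index $0$. Since $\Omega_{\Lambda_0}$ is anisotropic,

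$$
y\in\Lambda_0^\vee,\ (y,y)\in\mathbb Z_p\ \Longrightarrow\ y\in\Lambda_0.\tag{0.1}
$$

For a vertex lattice $\Lambda$, let $R_\Lambda$ be the image of $\Lambda_0\cap\Lambda^\vee$ in $\Omega_\Lambda$.

**Lemma 0.1.** *The subspace $R_\Lambda$ is isotropic, and contains every isotropic vector of $R_\Lambda^\perp$. Hence it is maximal isotropic.*

*Proof.* It is isotropic because $\Lambda_0\subset\Lambda_0^\vee$. Its orthogonal complement is the image of

$$
\big(\Lambda+(\Lambda_0\cap\Lambda^\vee)\big)^\vee=\Lambda^\vee\cap(\Lambda_0^\vee+\Lambda)=\Lambda+(\Lambda_0^\vee\cap\Lambda^\vee).
$$

If $y\in\Lambda_0^\vee\cap\Lambda^\vee$ has isotropic image, then $(y,y)\in\mathbb Z_p$, and $y\in\Lambda_0$ by (0.1). ∎

The cell decomposition comes from the following retraction. Put

$$
c(\Lambda)=(\Lambda\cap\Lambda_0)+p\Lambda^\vee,\tag{0.2}
$$

and call $\Lambda$ *critical* if $c(\Lambda)=\Lambda$.

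**Lemma 0.2.** *(i) For every vertex lattice $\Lambda$, the lattice $c(\Lambda)$ is a critical vertex lattice contained in $\Lambda$, and $c(\Lambda)\cap\Lambda_0=\Lambda\cap\Lambda_0$.*

*(ii) Let $\Lambda$ be critical and let $\Lambda'$ be a vertex lattice. The following are equivalent:*

- *(a) $c(\Lambda')=\Lambda$;*
- *(b) $\Lambda'\supset\Lambda$ and $\Lambda'\cap\Lambda_0=\Lambda\cap\Lambda_0$;*
- *(c) $\Lambda'\supset\Lambda$ and $(\Lambda'/\Lambda)\cap R_\Lambda=0$.*

*(iii) The only critical lattice of index $0$ is $\Lambda_0$.*

*Proof.* (i) Write $c=c(\Lambda)$. We have $\Lambda\cap\Lambda_0\subset c\subset\Lambda$. Hence $c\subset c^\vee$ and $c\cap\Lambda_0=\Lambda\cap\Lambda_0$. Moreover,

$$
pc^\vee=(p\Lambda^\vee+p\Lambda_0^\vee)\cap\Lambda=p\Lambda^\vee+(p\Lambda_0^\vee\cap\Lambda)\subset c,
$$

so $c$ is a vertex lattice. Finally, $(c\cap\Lambda_0)+pc^\vee$ contains $(\Lambda\cap\Lambda_0)+p\Lambda^\vee=c$, so $c$ is critical.

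(ii) By (i), (a) implies (b). If $\Lambda'\supset\Lambda$, then $\Lambda'\subset\Lambda^\vee$, and

$$
\Lambda'\cap\big(\Lambda+(\Lambda_0\cap\Lambda^\vee)\big)=\Lambda+(\Lambda'\cap\Lambda_0).
$$

This shows that (b) and (c) are equivalent.

Assume (b) and (c), and put $I=\Lambda'/\Lambda$. By Lemma 0.1, $I\cap R_\Lambda^\perp=I\cap R_\Lambda=0$. Hence $I^\perp+R_\Lambda=\Omega_\Lambda$, that is, $\Lambda^\vee=\Lambda'^\vee+(\Lambda_0\cap\Lambda^\vee)$. Multiplying by $p$ gives

$$
p\Lambda'^\vee\subset p\Lambda^\vee\subset p\Lambda'^\vee+(\Lambda\cap\Lambda_0).
$$

Adding $\Lambda\cap\Lambda_0=\Lambda'\cap\Lambda_0$, we obtain $c(\Lambda')=c(\Lambda)=\Lambda$.

(iii) Clearly $\Lambda_0$ is critical. Let $\Lambda$ be critical of index $0$, and suppose that $\Lambda_0\not\subset\Lambda$. Choose $y\in\Lambda_0$ with $y\notin\Lambda$ and $py\in\Lambda$. Then $y$ pairs integrally with $\Lambda\cap\Lambda_0$ and with $p\Lambda^\vee$, hence with $\Lambda$. So $y$ defines a nonzero isotropic vector of $\Omega_\Lambda$, which is impossible. Thus $\Lambda_0\subset\Lambda$, and equality follows from (0.1). ∎

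The next lemma will describe the irreducible components. Let $L$ be a submodule of some vertex lattice, and let $L_0$ be the quotient of $L/pL$ by its radical.

**Lemma 0.3.** *A vertex lattice $\Lambda\supset L$ is minimal among the vertex lattices containing $L$ if and only if the image $\bar L$ of $L$ in $\bar\Lambda$ has anisotropic orthogonal complement. All such minimal lattices have the same index $d(L)$, which depends only on $V$ and $L_0$.*

*Proof.* The vertex lattices $\Lambda'\subset\Lambda$ correspond to the isotropic subspaces $I=p\Lambda'^\vee/p\Lambda^\vee$ of $\bar\Lambda$, and $\Lambda'$ is the inverse image of $I^\perp$. Thus $L\subset\Lambda'$ if and only if $I\subset\bar L^\perp$. This proves the criterion.

If $\bar L^\perp$ is anisotropic, then $\bar L$ has no radical. So $\bar L\simeq L_0$ and $\bar\Lambda=\bar L\oplus\bar L^\perp$. The Witt class of $\bar\Lambda$ is fixed, so the anisotropic space $\bar L^\perp$ is determined by $L_0$. Hence so are $\dim\bar\Lambda$ and $k(\Lambda)$. ∎

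Let $N_k(L)$ be the number of vertex lattices of index $k$ which contain $L$.

**Lemma 0.4.** *If $L$ spans a nondegenerate subspace with anisotropic (possibly zero) orthogonal complement, then all $N_k(L)$ are finite.*

*Proof.* Let $\Lambda\supset L$ be a vertex lattice. Write $y\in\Lambda$ as $y_1+y_2$, with $y_1$ in the span of $L$ and $y_2\perp L$. Then $y_1$ lies in the dual of $L$. Since $(y,y)$ is integral, $(y_2,y_2)$ is bounded, and hence so is $y_2$. Thus $\Lambda$ lies in a lattice $A$ depending only on $L$, and $\Lambda\supset p\Lambda^\vee\supset pA^\vee$. ∎

## §1. Rapoport–Zink spaces and special cycles

Let $\Omega$ be one of the spaces $\Omega_\Lambda$, of Witt index $k$. Put $\Omega_{\mathbb F}=\Omega\otimes\mathbb F$, and let $\Phi$ be the Frobenius operator whose fixed space is $\Omega$. It is $p$-linear in case (O) and $p^2$-linear in case (U). The $\Phi$-stable subspaces of $\Omega_{\mathbb F}$ are those spanned by subspaces of $\Omega$.

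In case (O), consider the isotropic subspaces $U\subset\Omega_{\mathbb F}$ of dimension $k+1$ with $\dim(U\cap\Phi U)=k$. They form a variety with two connected components, one in each family of maximal isotropic subspaces. Both are defined over $\mathbb F_{p^2}$, and a reflection of $\Omega$ exchanges them. Let $Y(\Omega)$ be either component.

In case (U), extend the form to $\Omega_{\mathbb F}$ so that it is linear in the first variable and $p$-linear in the second. Then $(y,x)^p=(\Phi x,y)$. For $U^\perp=\{x;\ (x,U)=0\}$ we therefore have $U^{\perp\perp}=\Phi U$. Let $Y(\Omega)$ be the variety of isotropic subspaces $U$ of dimension $k$. For such a $U$, both $U$ and $\Phi U$ are hyperplanes in $U^\perp$.

In case (O), let $\mathrm{RZ}$ be the basic Rapoport–Zink space for the spinor similitude group of a self-dual quadratic $\mathbb Z_p$-lattice of rank $n+2$ [4]. In case (U), let it be the unramified unitary Rapoport–Zink space of signature $(n-1,1)$ [18]. Let $\mathcal N$ be the reduced scheme of one connected component.

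The space $V$ of special quasi-endomorphisms, resp. quasi-homomorphisms, of the framing object is as in §0. For $z\in\mathcal N(\mathbb F)$, let $\Lambda(z)\subset V$ consist of the elements which are integral at $z$. The special cycle $\mathcal Z(L)$ is the reduced closed subscheme with

$$
\mathcal Z(L)(\mathbb F)=\{z;\ L\subset\Lambda(z)\}.\tag{1.1}
$$

We use the following facts. For case (O), see [4], §§5–6, and [9], §4. For case (U), see [18], [7] and [8], §2.

**Proposition 1.1.** *(i) Each $\Lambda(z)$ is a vertex lattice.*

*(ii) For a vertex lattice $\Lambda$, the cycle $\mathcal Z(\Lambda)$ is smooth, projective and connected of dimension $k(\Lambda)$. There is an isomorphism $\mathcal Z(\Lambda)\simeq Y(\Omega_\Lambda)$, $z\mapsto U$, such that $\Lambda(z)/\Lambda=U\cap\Omega_\Lambda$.*

The vertex lattices of [4] are the duals of ours. In case (U), the references use coisotropic subspaces of dimension $k+1$; passing to annihilators gives the description above.

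Let $Y^\circ(\Omega)\subset Y(\Omega)$ be the dense open subset where $U\cap\Omega=0$. By Proposition 1.1, the locus in $\mathcal N$ where $\Lambda(z)=\Lambda$ is isomorphic to $Y^\circ(\Omega_\Lambda)$. So there is a partition into locally closed subsets

$$
\mathcal Z(L)=\coprod_{\Lambda\supset L}Y^\circ(\Omega_\Lambda).\tag{1.2}
$$

By Lemma 0.3, a nonempty $\mathcal Z(L)$ has pure dimension $d(L)$. Its irreducible components are the $\mathcal Z(\Lambda)$ with $\Lambda\supset L$ of index $d(L)$.

The strata in (1.2) do not have pure cohomology in general. We will group them into larger pieces which do.

## §2. The open cell of a Deligne–Lusztig variety

Let $R\subset\Omega$ be a maximal isotropic subspace, so that $\dim R=k$, and put

$$
C(\Omega,R)=\{U\in Y(\Omega);\ U\cap R=0\}.
$$

This condition only excludes the finitely many nonzero vectors of $R$. The next lemma shows that it is equivalent to the Schubert condition $U\cap R_{\mathbb F}=0$.

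**Lemma 2.1.** *For $U\in Y(\Omega)$, the subspace $J=U\cap R_{\mathbb F}$ is $\Phi$-stable.*

*Proof.* Note that $\Phi J=\Phi U\cap R_{\mathbb F}$ has the same dimension as $J$.

Consider case (O). If $J\subset\Phi U$, then $J\subset\Phi J$, and we are done. Otherwise $U=(U\cap\Phi U)+J$. The subspace $\Phi J$ is orthogonal to the first summand because $\Phi U$ is isotropic, and to the second because $R$ is. Hence $\Phi J\subset U^\perp=U$, so $\Phi J\subset J$.

In case (U), the line $(R^\perp/R)_{\mathbb F}$ has no nonzero isotropic vector. Hence $U\cap R^\perp_{\mathbb F}=J$. It follows that $U^\perp\cap R_{\mathbb F}=(U+R_{\mathbb F}^\perp)^\perp$ has dimension $\dim J$. This space contains both $J$ and $\Phi J$, so they are equal. ∎

**Proposition 2.2.** *The variety $C(\Omega,R)$ is isomorphic to $H_k$ over $\mathbb F_{p^2}$.*

*Proof.* Choose a basis $e_1,\dots,e_k$ of $R$, and vectors $f_1,\dots,f_k\in\Omega$ spanning an isotropic subspace, with $(e_i,f_j)=\delta_{ij}$. Let $\Omega_0$ be the orthogonal complement of all these vectors. It is anisotropic.

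In case (O), $\Omega_0\otimes\mathbb F_{p^2}$ has a basis of isotropic vectors $u,v$ with $\Phi u=v$, $\Phi v=u$ and $(u,v)=1$. If $U\cap R_{\mathbb F}=0$, then $U\cap R_{\mathbb F}^\perp$ is a line, and it maps onto $\mathbb Fu$ or $\mathbb Fv$ in $(R^\perp/R)_{\mathbb F}$. The two possibilities occur in the two families of maximal isotropic subspaces. After exchanging $u$ and $v$ if necessary, we may assume that the first occurs on $Y(\Omega)$.

Thus $C(\Omega,R)$ consists of those $U\in Y(\Omega)$ which are complementary to $R_{\mathbb F}+\mathbb Fv$. The isotropic complements of this subspace form an affine space. Each has a unique basis

$$
u'=u-\sum_jx_je_j,\qquad f_i'=f_i+x_iv+\sum_ja_{ij}e_j,\qquad a_{ij}=-a_{ji}.
$$

The vector $v'=\Phi u'=v-\sum_jx_j^pe_j$ does not lie in $U$, and $U+\mathbb Fv'$ meets $R_{\mathbb F}$ trivially. So $\dim(U\cap\Phi U)=k$ if and only if every $\Phi f_i'$ lies in $U+\mathbb Fv'$. Now

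$$
\Phi f_i'-f_i'-x_i^pu'+x_iv'=\sum_j\big(a_{ij}^p-a_{ij}+x_i^px_j-x_ix_j^p\big)e_j.
$$

The condition is therefore (I.1).

In case (U), let $u$ span $\Omega_0$, with $(u,u)=1$. By the proof of Lemma 2.1, $U$ lies in $C(\Omega,R)$ exactly when it is complementary to $R^\perp_{\mathbb F}$. It then has a unique basis $f_i'=f_i+x_iu+\sum_ja_{ij}e_j$, and

$$
(f_i',f_j')=a_{ij}+a_{ji}^p+x_ix_j^p.
$$

Again we obtain (I.1).

In both cases the equations define a smooth scheme. So they define $C(\Omega,R)$ with its reduced structure. ∎

**Proposition 2.3.** *The geometric Frobenius of $\mathbb F_{p^2}$ acts on $H_c^a(H_k)$ by the scalar $(-p)^a$, and $H_c^{2k}(H_k)$ has dimension $1$. In case (O), $H^a_c(H_k)=0$ for odd $a$, and $H_{2i}(H_k)$ is spanned by the classes of subvarieties of dimension $i$.*

*Proof.* We decompose the cohomology under the abelian Galois group of $H_k\to\mathbb A^k$. Fix a nontrivial character $\psi$ of $\mathbb F_p$.

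In case (O), we obtain

$$
H^*_c(H_k)=\bigoplus_AH_c^*\big(\mathbb A^k,\mathcal L_\psi(f_A)\big),\qquad f_A=\sum_{i,j}A_{ij}x_ix_j^p,
$$

where $A$ runs over the alternating $k\times k$ matrices over $\mathbb F_p$, and $\mathcal L_\psi$ is the Artin–Schreier sheaf. Let $A$ have rank $2s$. After an $\mathbb F_p$-linear change of coordinates, $f_A$ is a sum of $s$ terms $xy^p-x^py$ in separate variables.

Since $g^p$ and $g$ define the same sheaf,

$$
\mathcal L_\psi(xy^p-x^py)\simeq\mathcal L_\psi\big(x^p(y^{p^2}-y)\big).
$$

This sheaf has no compactly supported cohomology on a line $y=y_0$ with $y_0\notin\mathbb F_{p^2}$. It is trivial on the $p^2$ remaining lines. Restriction to those lines is therefore an isomorphism on $H_c^*$.

By the Künneth formula, the summand of $A$ is $\bar{\mathbb Q}_\ell(s-k)^{p^{2s}}$, placed in degree $2(k-s)$. It restricts injectively to the inverse image in $H_k$ of a union of affine subspaces of dimension $k-s$. These restriction maps respect the decomposition by characters. Hence $H_c^{2i}(H_k)$ injects into the top cohomology of a closed subvariety of dimension $i$. Dualizing gives the assertion about cycles.

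In case (U), the Galois group is the group of skew-hermitian $k\times k$ matrices over $\mathbb F_{p^2}$. Its characters are $a\mapsto\psi(\mathrm{tr}(Ba))$ with $B$ skew-hermitian. The group $GL_k(\mathbb F_{p^2})$ acts on $H_k$ by

$$
(x,a)\mapsto(gx,\ g\,a\,{}^t\bar g),
$$

and with this action we can make $B$ diagonal. The character then depends only on the entries $a_{ii}$. So its isotypic part is the corresponding summand of $H_c^*(H_1^k)$.

The curve $H_1$ is the Hermitian curve with its one point at infinity removed. It is irreducible of genus $p(p-1)/2$ and has $p^3$ points over $\mathbb F_{p^2}$. Thus its completion attains the Weil bound, and Frobenius acts on $H_c^1(H_1)$ by $-p$. The Künneth formula finishes the proof.

In both cases only the trivial character contributes in degree $2k$. ∎

## §3. Cell decomposition and purity

Suppose that $\mathcal Z(L)\neq\emptyset$. By (1.1), $L$ lies in a vertex lattice, and hence in one of index $0$. Fix such a lattice $\Lambda_0\supset L$. For a critical lattice $\Lambda$, put

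$$
C(\Lambda)=\{z\in\mathcal N;\ c(\Lambda(z))=\Lambda\}.
$$

Define the *height* of a vertex lattice $\Lambda$ to be the length of $\Lambda_0/(\Lambda\cap\Lambda_0)$. Let $\mathcal Z(L)_h$ be the set of $z\in\mathcal Z(L)$ for which $\Lambda(z)$ has height at most $h$.

**Theorem 3.1.** *(i) For $\Lambda$ critical, $C(\Lambda)$ is open in $\mathcal Z(\Lambda)$ and isomorphic to $H_{k(\Lambda)}$.*

*(ii) The set $\mathcal Z(L)_h$ is closed and proper over $\mathbb F$. The difference $\mathcal Z(L)_h-\mathcal Z(L)_{h-1}$ is the disjoint union, as a scheme, of the $C(\Lambda)$ with $\Lambda\supset L$ critical of height $h$. There are finitely many such $\Lambda$.*

*(iii) The only cell of dimension $0$ is $C(\Lambda_0)$.*

*Proof.* By Lemma 0.2 (ii) and Proposition 1.1, $C(\Lambda)$ lies in $\mathcal Z(\Lambda)$ and corresponds to $C(\Omega_\Lambda,R_\Lambda)$. So (i) follows from Lemma 0.1 and Proposition 2.2. Assertion (iii) is Lemma 0.2 (iii).

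The sets $C(\Lambda)$ partition $\mathcal N$, and on $C(\Lambda)$ we have

$$
\Lambda(z)\cap\Lambda_0=\Lambda\cap\Lambda_0.
$$

Since $L\subset\Lambda_0$, the condition $L\subset\Lambda(z)$ is therefore equivalent to $L\subset\Lambda$. Thus $C(\Lambda)$ lies in $\mathcal Z(L)$ if $L\subset\Lambda$, and is disjoint from it otherwise.

The height of $\Lambda(z)$ equals that of $\Lambda$ on $C(\Lambda)$. By Lemma 0.2 (ii), it is strictly smaller on $\mathcal Z(\Lambda)-C(\Lambda)$. Hence $\mathcal Z(L)_h$ is the union of the $\mathcal Z(\Lambda)$ with $\Lambda\supset L$ critical of height at most $h$. Such lattices contain $p^h\Lambda_0$, so they are finite in number by Lemma 0.4. In $\mathcal Z(L)_h-\mathcal Z(L)_{h-1}$, the finitely many disjoint sets $C(\Lambda)=\mathcal Z(\Lambda)-\mathcal Z(L)_{h-1}$ are closed, and hence also open. ∎

**Theorem 3.2.** *(i) For every $h\ge0$, the variety $\mathcal Z(L)_h$ is connected, and $H^a(\mathcal Z(L)_h)$ is pure of weight $a$.*

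*(ii) In case (O), it has no cohomology in odd degrees, and its homology is spanned by algebraic cycles.*

*(iii) If $\mathcal Z(L)$ is proper and $L'\supset L$, then $H^a(\mathcal Z(L))\to H^a(\mathcal Z(L'))$ is surjective.*

*Proof.* Write $Z_h=\mathcal Z(L)_h$. By Theorem 3.1 and Proposition 2.3, $H_c^a(Z_h-Z_{h-1})$ is pure of weight $a$. Assume inductively that $H^a(Z_{h-1})$ is pure of weight $a$. Then the connecting maps $H^a(Z_{h-1})\to H_c^{a+1}(Z_h-Z_{h-1})$ vanish, and we obtain exact sequences

$$
0\to\bigoplus_\Lambda H_c^a(C(\Lambda))\to H^a(Z_h)\to H^a(Z_{h-1})\to0.\tag{3.1}
$$

Here $\Lambda\supset L$ runs over the critical lattices of height $h$. This proves purity, and in case (O) the vanishing in odd degrees. Only the cell $C(\Lambda_0)$ contributes to $H^0$, so $Z_h$ is connected.

In the dual of (3.1), the class of a subvariety of $C(\Lambda)$ lifts to the class of its closure. So the assertion about cycles follows by induction from Proposition 2.3.

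For (iii), we may assume that $\mathcal Z(L')\ne\emptyset$, and choose $\Lambda_0\supset L'$. Then $\mathcal Z(L)-\mathcal Z(L')$ is also a union of cells, filtered by the height. So its $H^a_c$ is pure of weight $a$, and the connecting map from $H^a(\mathcal Z(L'))$ vanishes. ∎

Since $\mathcal Z(L)$ is the increasing union of the $\mathcal Z(L)_h$, and equals one of them when it is proper, Theorems 1 and 2 follow.

**Corollary 3.3.** *If $\mathcal Z(L)$ is proper of dimension $d$, then $b_a\le b_{a+2j}$ whenever $j\ge0$ and $a+j\le d$.*

*Proof.* The cycle is equidimensional. It is projective, since bounded parts of a Rapoport–Zink space embed in Grassmannians ([12], Chapter 2). For such a variety, the kernel of $H^a\to IH^a$ is the part of weight less than $a$ ([1], Theorem 2.1). Hence $H^*$ embeds in $IH^*$, compatibly with multiplication by an ample class. Now apply the hard Lefschetz theorem for $IH^*$. ∎

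## §4. Betti numbers and representation densities

By purity, the Betti numbers can be computed from any partition of $\mathcal Z(L)$, in particular from (1.2). Put

$$
Q_k(t)=\prod_{i=1}^k(t^2-p^{2i})\ \ \text{in case (O)},\qquad Q_k(t)=\prod_{i=1}^{2k}\big(t+(-p)^i\big)\ \ \text{in case (U)}.
$$

The following lemma can be read off from [10]. We include a short proof.

**Lemma 4.1.** *If $\Omega$ has Witt index $k$, then $P(Y^\circ(\Omega);t)=Q_k(t)$.*

*Proof.* Partition $C(\Omega,R)\simeq H_k$ according to the subspace $I=U\cap\Omega$. The pieces are $Y^\circ(\Omega)$ and varieties $Y^\circ(I^\perp/I)$ of smaller index, all over $\mathbb F_{p^2}$. By Proposition 2.3, the trace formula and induction on $k$, the polynomial $P(Y^\circ(\Omega);t)$ is monic of degree $2k$, is even in case (O), and satisfies

$$
\#Y^\circ(\Omega)(\mathbb F_{p^{2r}})=P\big(Y^\circ(\Omega);-(-p)^r\big),\qquad r\ge1.
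$$

It therefore suffices to show that there are no such points for $r\le k$ in case (O), and for $r\le2k$ in case (U). We may assume $k\ge1$.

Let $U\in Y^\circ(\Omega)$ and put $e=\dim U$. Then $U$ contains no nonzero $\Phi$-stable subspace, and $\dim(U\cap\Phi U)=e-1$. Put $U_i=U\cap\Phi U\cap\dots\cap\Phi^iU$. The dimension of $U_i$ drops by at most one at each step. If $U_{i+1}=U_i$, then $U_i$ is $\Phi$-stable, hence zero. So $U_{e-1}$ is a line $\mathbb Fy$.

The vectors $y,\Phi^{-1}y,\dots,\Phi^{1-e}y$ lie in $U$. They are independent, since otherwise they would span a $\Phi$-stable subspace. Let $\Sigma$ be the span of all $\Phi^iy$. It is $\Phi$-stable and contains $U+\Phi U$, hence it contains $U^\perp$. So $\Sigma^\perp$ is a $\Phi$-stable subspace of $U^{\perp\perp}$, which is $U$ or $\Phi U$. Thus $\Sigma^\perp=0$ and $\Sigma=\Omega_{\mathbb F}$.

If $U$ is defined over $\mathbb F_{p^{2r}}$, then the line $\mathbb Fy$ is fixed by $\Phi^{2r}$ in case (O) and by $\Phi^r$ in case (U). This forces $2r\ge2k+2$, resp. $r\ge2k+1$. ∎

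**Theorem 4.2.** *If $\mathcal Z(L)$ is proper, then*

$$
\sum_ab_a(\mathcal Z(L))\,t^a=\sum_kN_k(L)\,Q_k(t).\tag{4.1}
$$

*Proof.* By Theorem 3.2, the left side is $P(\mathcal Z(L);t)$. Apply (1.2) and Lemma 4.1. ∎

It remains to express $N_k(L)$ as a density. For $\mathbf x\in V^r$, let $Q(\mathbf x)$ be the matrix $\frac12((x_i,x_j))$ in case (O), and $((x_i,x_j))$ in case (U). For each index $k$ which occurs, fix a vertex lattice $\Lambda_k$ of that index, and let $S_k$ be the value of $Q$ on a basis. The representation density is

$$
\alpha_p(S_k,T)=\lim_{e\to\infty}p^{-e\delta}\ \#\{\mathbf x\in(\Lambda_k/p^e\Lambda_k)^r;\ Q(\mathbf x)\equiv T\bmod p^e\},
$$

where $\delta$ is the dimension over $\mathbb Q_p$ of a nonsingular fiber of $Q$.

**Proposition 4.3.** *Let $L$ have basis $\mathbf x$, with $T=Q(\mathbf x)$ nonsingular of size $n+1$ in case (O), and of size $n$ in case (U). Then*

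$$
N_k(L)=2p^{2k+2}\,\frac{\alpha_p(S_k,T)}{\alpha_p(S_k,S_k)}\ \ \text{in case (O)},\qquad N_k(L)=\frac{\alpha_p(S_k,T)}{\alpha_p(S_k,S_k)}\ \ \text{in case (U)}.
$$

*Proof.* The first part of the argument is that of [6], Theorem 8.15. Give volume $1$ to $\Lambda_k$ and to the lattice of integral symmetric, resp. hermitian, matrices. Then $\alpha_p(S_k,T)$ is the volume of $Q^{-1}(T)\cap\Lambda_k^r$ for the quotient of the two volume forms.

Consider case (O), with $r=n+1$. The group $SO(V)$ acts simply transitively on $Q^{-1}(T)$. The group $GL_r$ multiplies both volume forms by $\det^{n+2}$, and so preserves their quotient. Over $\bar{\mathbb Q}_p$, the group $SO(V)\times GL_r$ is transitive on nondegenerate $r$-tuples. Hence the Haar measure $\mu$ on $SO(V)$ obtained through $g\mapsto g^{-1}\mathbf x$ does not depend on $\mathbf x$.

Since $O(\Lambda_k)$ contains a reflection, $SO(V)$ is transitive on the vertex lattices of index $k$. Therefore

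$$
\alpha_p(S_k,T)=\mu\{g;\ L\subset g\Lambda_k\}=N_k(L)\,\mu(SO(\Lambda_k)).\tag{4.2}
$$

To find the constant, take an orthogonal basis $y_1,\dots,y_{n+2}$ of $\Lambda_k$, and use it to define $S_k$. The set $Q^{-1}(S_k)\cap\Lambda_k^{n+2}$ is the $O(\Lambda_k)$-orbit of this basis. Forgetting the last vector maps it two-to-one onto the $SO(\Lambda_k)$-orbit of $(y_1,\dots,y_{n+1})$. The Jacobian of the remaining $n+2$ equations with respect to the last vector has absolute value $|\det S_k|=p^{-2k-2}$. Thus

$$
\alpha_p(S_k,S_k)=2p^{2k+2}\mu(SO(\Lambda_k)).
$$

In case (U), the same argument gives (4.2) with $U(V)$ in place of $SO(V)$, and the constant is found by taking $L=\Lambda_k$. ∎

Theorem 3 follows from Lemma 0.4, Theorem 4.2 and Proposition 4.3. The leading coefficient in (4.1) is the number $N_{d(L)}(L)$ of irreducible components. So this number is given by a single representation density, for every $n$.

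## §5. Generating series

In this section we are in case (O). Let $V_{\mathbb Q}$ be a rational quadratic space of signature $(n,2)$ which has a self-dual lattice at $p$, and put $G=\mathrm{GSpin}(V_{\mathbb Q})$. Let $\mathcal M$ be the smooth integral model over $\mathbb Z_{(p)}$ of the Shimura variety of level $K_pK^p$, with $K_p$ hyperspecial and $K^p$ neat.

Fix $r$ with $1\le r\le n+1$, and a $K^p$-stable compact open subset $\omega\subset V_{\mathbb Q}(\mathbb A_f^p)^r$. For $T\in\mathrm{Sym}_r(\mathbb Q)$, the scheme $\mathcal Z(T,\omega)$ is finite and unramified over $\mathcal M$. It parametrizes the $r$-tuples $\mathbf j$ of special endomorphisms with $Q(\mathbf j)=T$ which the level structure carries into $\omega$. We allow $T$ to be singular. Let $\mathcal Z(T,\omega)^{ss}$ be the reduced inverse image of the supersingular locus of $\mathcal M\otimes\mathbb F$.

Let $V'$ be the positive definite space which agrees with $V_{\mathbb Q}$ at the finite places other than $p$, and has $V'_p=V$. Put $G'=\mathrm{GSpin}(V')$. The components of $\mathrm{RZ}$ are indexed by $i\in\mathbb Z$, and $g\in G'(\mathbb Q_p)$ shifts the index by the valuation of its spinor norm $\nu(g)$. Write $\mathcal Z(\mathbf x)^{(i)}$ for the special cycle of the span of $\mathbf x$ in the $i$-th component. The uniformization theorem ([4], §7; for the cycles, see [9]) gives

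$$
\mathcal Z(T,\omega)^{ss}=G'(\mathbb Q)\Big\backslash\coprod_{(\mathbf x,i,gK^p)}\mathcal Z(\mathbf x)^{(i)}.\tag{5.1}
$$

Here $\mathbf x\in V'(\mathbb Q)^r$ satisfies $Q(\mathbf x)=T$, and $gK^p\in G(\mathbb A_f^p)/K^p$ satisfies $g^{-1}\mathbf x\in\omega$.

For a Schwartz function $\varphi$ on $V'(\mathbb A_f)^r$ and $\tau$ in the Siegel half space of genus $r$, put

$$
E(\tau,\varphi)=\int_{SO(V')(\mathbb Q)\backslash SO(V')(\mathbb A_f)}\ \sum_{\mathbf x\in V'(\mathbb Q)^r}\varphi(h^{-1}\mathbf x)\,q^{Q(\mathbf x)}\,dh,\tag{5.2}
$$

where $q^T=e^{2\pi i\,\mathrm{tr}(T\tau)}$ and $dh$ has total volume $1$.

Each Fourier coefficient of (5.2) is an orbital integral. Since $r<\dim V'$, every $\mathbf x$ is fixed by a reflection, so these integrals are invariant under $O(V')(\mathbb A_f)$. Thus (5.2) is also the average over the full orthogonal group. By the Siegel–Weil formula for anisotropic spaces ([5] for even $n$, [14] for odd $n$), it is the value at $s=\frac12(n+1-r)$ of the Siegel Eisenstein series of weight $\frac n2+1$ attached to $\varphi$, divided by $2$ when $r=n+1$.

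Let $\varphi_k$ be the characteristic function of $\Lambda_k^r\times\omega$. Let $\varphi_k^{\rm irr}$ be the characteristic function of the subset on which the image of the $p$-component in $\bar\Lambda_k$ has anisotropic orthogonal complement. This condition depends only on the class modulo $p\Lambda_k^\vee$, so $\varphi_k^{\rm irr}$ is a Schwartz function.

Let $\mathcal S_k$ be the set of triples $(\Lambda,i,gK^p)$ with $\Lambda$ a vertex lattice of index $k$, and put $m_k=\#\,G'(\mathbb Q)\backslash\mathcal S_k$. This is the number of strata of dimension $k$ in the supersingular locus.

**Theorem 5.1.** *(i) For $1\le r\le n+1$,*

$$
\sum_TP\big(\mathcal Z(T,\omega)^{ss};t\big)\,q^T=\sum_km_k\,E(\tau,\varphi_k)\prod_{i=1}^k(t^2-p^{2i}),\tag{5.3}
$$

$$
\sum_T\#\mathrm{Irred}\big(\mathcal Z(T,\omega)^{ss}\big)\,q^T=\sum_km_k\,E(\tau,\varphi_k^{\rm irr}).\tag{5.4}
$$

*(ii) If $r=n+1$ and $\det T\ne0$, then $\mathcal Z(T,\omega)\otimes\mathbb F$ is supersingular, its cohomology is pure and even, and the coefficient of $q^T$ in (5.3) is $\sum_ab_a(\mathcal Z(T,\omega)\otimes\mathbb F)\,t^a$.*

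*Proof.* We first check that $G'(\mathbb Q)$ acts freely on $\mathcal S_k$. If $\gamma$ fixes a triple, then $\nu(\gamma)$ is positive and is a unit at all primes, so $\nu(\gamma)=1$. Hence $\gamma$ lies in a compact subgroup of $G'(\mathbb A)$, and has finite order. Since $K^p$ is neat, $\gamma=1$.

By (5.1) and (1.2), $\mathcal Z(T,\omega)^{ss}$ is therefore partitioned into injective images of the varieties $Y^\circ(\Omega_\Lambda)$. The number of pieces of index $k$ is

$$
\sum_{(\Lambda,i,gK^p)\in G'(\mathbb Q)\backslash\mathcal S_k}\#\{\mathbf x\in V'(\mathbb Q)^r;\ Q(\mathbf x)=T,\ \mathbf x\in\Lambda^r,\ g^{-1}\mathbf x\in\omega\}.\tag{5.5}
$$

The set $\mathcal S_k$ is a finite union of $G'(\mathbb A_f)$-orbits. Each contains a triple $(\Lambda_k,i,K^p)$, whose stabilizer $K'$ is compact and open. By freeness, the counting measure on $G'(\mathbb Q)\backslash G'(\mathbb A_f)/K'$ comes from an invariant measure. Also $G'(\mathbb A_f)\to SO(V')(\mathbb A_f)$ is surjective. Hence on each orbit the average of the summands in (5.5) is the $T$-th coefficient of $E(\tau,\varphi_k)$. So (5.5) is $m_k$ times this coefficient, and Lemma 4.1 gives (5.3).

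The irreducible components are the closures of those pieces for which $\Lambda$ is minimal among the vertex lattices containing $\mathbf x$. By Lemma 0.3, these are counted by replacing $\varphi_k$ with $\varphi_k^{\rm irr}$. This gives (5.4).

For (ii), recall that special endomorphisms lie in the slope zero part of the crystalline realization of $V_{\mathbb Q}$. At a point which is not supersingular, this part has rank at most $n$. So all points of the cycle are supersingular.

If the cycle is nonempty, $G'(\mathbb Q)$ is transitive on the $\mathbf x$ in (5.1), with stabilizer the center $\mathbb Q^\times$. The center acts freely on the pairs $(i,gK^p)$. Thus $\mathcal Z(T,\omega)^{ss}$ is a finite disjoint union of the proper varieties $\mathcal Z(\mathbf x)^{(i)}$, and Theorem 3.2 applies. ∎

Taking the coefficient of $t^a$ in (5.3), we obtain the Eisenstein series of Theorem 4.

## §6. Examples

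**Hilbert–Blumenthal surfaces.** Let $n=2$, with $p$ inert in the real quadratic field, and let $L$ be integral and nondegenerate of rank $3$. The indices are $0$ and $1$, and (4.1) reads

$$
\sum_ab_at^a=N_0+N_1(t^2-p^2)=1+N_1t^2.
$$

We have $S_1=pS$, with $S$ unimodular and non-split. Since

$$
\alpha_p(pS,T)=p^6\alpha_p(S,p^{-1}T),\qquad \alpha_p(pS,pS)=2p^{10}(1-p^{-4}),
$$

Proposition 4.3 gives $N_1=(1-p^{-4})^{-1}\alpha_p(S,p^{-1}T)$. This is Theorem 8.15 of [6]. The generating function for the numbers of projective lines, asked for there, is $m_1E(\tau,\varphi_1)$.

**Cycles of dimension two.** In case (O), if $\mathcal Z(L)$ is proper of dimension $2$, then

$$
b_0=N_0-p^2N_1+p^6N_2=1,\qquad b_2=N_1-(p^2+p^4)N_2,\qquad b_4=N_2.
$$

For a single component, $N_2=1$, $N_1=(p+1)(p^3+1)$ and $N_0=(p^2+1)(p^3+1)$. We find $b_2=p^3-p^2+p+1$, the second Betti number of the Fermat surface of degree $p+1$.

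**Comparison with intersection numbers.** In case (U), let $L$ be a lattice of rank $n$, and put $\mathfrak m(a)=\prod_{i=1}^{a-1}(1-(-p)^i)$. Li and Zhang [8] prove that the arithmetic intersection number of the $n$ special divisors defined by a basis of $L$ is

$$
\mathrm{Int}(L)=\sum_{L\subset L'\subset L'^\vee}\mathfrak m\big(\dim\,(L'^\vee/L')\otimes\mathbb F_{p^2}\big).
$$

For a vertex lattice of index $k$, the summand is $\mathfrak m(2k+1)=Q_k(-1)$. By Theorem 4.2, the Euler characteristic of $\mathcal Z(L)$ is therefore exactly the part of this sum which comes from vertex lattices.
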